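\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\soc}{\mathrm{soc}}
\newcommand{\dv}{\underline{\dim}\,}
\newcommand{\Inj}{\mathsf{I}}
\newcommand{\cB}{\mathcal{B}}
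\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\begin{center}
{\Large \bf Weyl Modules for Toroidal Lie Algebras\\[3pt] and Nilpotent Commuting Matrices}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study local Weyl modules for toroidal Lie algebras in two variables. For every simply-laced type and every highest weight, we identify the graded Weyl module with the pure part of the homology of an explicit projective variety, a quiver Grassmannian. We then use this realization to prove the Feigin--Loktev character conjecture for a family of weights of $\fsl_r$ that contains all rectangular weights and all sums of at most three fundamental weights. The first case of this family gives a new proof of Haiman's $(n+1)^{n-1}$ theorem. Finally, we prove that the scheme of pairs of commuting nilpotent $n\times n$ matrices is reduced, and we determine the multiplicity of every irreducible $\GL_n$-module in its coordinate ring.
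\end{abstract}

\section{Introduction}

Toroidal Lie algebras and their twisted forms underlie almost all extended affine Lie algebras, and one would like to know their representations as well as one knows those of affine Lie algebras. Kong, Li, Tan and Wang \cite{KLTW} identified the restricted modules for twisted toroidal Lie algebras with equivariant twisted modules for toroidal vertex algebras. A correspondence of this kind leaves open the structure and the size of the universal integrable modules. At level one these were determined by Kodera \cite{Ko}. At level zero the universal objects are the local Weyl modules of \cite{CP,FL1}. With one loop variable they are well understood, and in simply-laced type they are homology groups of Nakajima quiver varieties (see \cite{KN}).

With two loop variables much less is known. Every local Weyl module for a double loop algebra, twisted or not, is obtained from a tensor product of graded modules $W(\lambda)$ for the current algebra $\g[x,y]=\g\otimes\C[x,y]$ (see \cite{FL1,CFK,FKKS}), so the problem is to determine $W(\lambda)$. Feigin and Loktev \cite{FL1} computed $W(n\omega_1)$ for $\fsl_r$ by means of Haiman's theorem that the diagonal coinvariants of $S_n$ have dimension $(n+1)^{n-1}$ \cite{H}. In \cite{FL2} they found a lower bound for every $W(\lambda)$ in type $A$ and conjectured that it is exact. The difficulty is the upper bound.

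In this paper, we give a geometric realization of $W(\lambda)$ for all $\lambda$ in all simply-laced types. We deduce the Feigin--Loktev conjecture for a family of weights that includes all rectangular ones, and we apply this to commuting matrices. As far as we know, these results are new, apart from the cases $n\omega_1$ and $n\omega_{r-1}$ and examples of small size.

We now describe the results more precisely. Let $\g\ne\fsl_2$ be simple of type $ADE$ and let $\lambda\neq0$ be a dominant weight. To $\lambda$ we attach a finite-dimensional module $T$ over the preprojective algebra of the affine Dynkin diagram of $\g$. Let $\Gr_\beta(T)$ be the projective variety of submodules of $T$ of dimension vector $\beta$. For a variety $\cY$, let $A(\cY)$ be the part of lowest Hodge weight in its Borel--Moore homology. Our main result (Theorem \ref{main}) is a graded isomorphism
\[
W(\lambda)\simeq\bigoplus_\beta A(\Gr_\beta(T)).
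\]

For $\g=\fsl_r$, write $\lambda=\omega_{\mu_1}+\cdots+\omega_{\mu_n}$ with $r>\mu_1\ge\cdots\ge\mu_n>0$. For $a,\mu\in\Z^n$, write $a\ge\mu$ if $a_1+\cdots+a_s\ge\mu_1+\cdots+\mu_s$ for all $s$, with equality for $s=n$. The count by generalized parking functions in \cite{FL2} can be written as
\begin{equation}\label{FL}
\dim W(\lambda)=\sum_{a\ge\mu}\binom{r}{a_1}\cdots\binom{r}{a_n}.
\end{equation}
We prove (\ref{FL}), together with its refinement to characters, whenever $\mu_2,\dots,\mu_{n-1}$ are all equal, with at most one exception which differs from the others by $1$ (Theorem \ref{character}). Haiman's theorem is not used. We do not prove (\ref{FL}) for the remaining weights. For those, our main result reduces it to the purity of the homology of $\Gr_\beta(T)$.

Next, let $X,Y$ be generic $n\times n$ matrices and set
\[
R_n=\C[\fgl_n\times\fgl_n]\big/\big(\text{entries of }[X,Y],\ \tr(X^aY^b)\text{ for }a+b>0\big).
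\]
We prove (Theorem \ref{commuting}) that $R_n$ is an integral domain, and that
\[
\dim(E\otimes R_n)^{\GL_n}=\sum_{a\ge0}\dim E_a
\]
for every rational $\GL_n$-module $E$ of finite dimension. This is an analogue, for two commuting matrices, of Kostant's theorems on the nilpotent cone \cite{Kos}. Irreducibility of the underlying variety is due to Baranovsky \cite{Ba}.

The proof of the main result uses the cohomological Hall algebra of nilpotent preprojective modules \cite{SV,YZ}, which Diaconescu, Porta, Sala, Schiffmann and Vasserot \cite{DPSSV} identified in affine type. Both $W(\lambda)$ and $\bigoplus_\beta A(\Gr_\beta(T))$ turn out to be quotients of this algebra. The new step is to compute the second kernel in terms of Euler classes attached to certain rigid modules, and to show that these classes vanish in the first quotient. The varieties $\Gr_\beta(T)$ are the Demazure quiver Grassmannians of Savage and Tingley \cite{ST}, in dual form. The category $\cF$ used below belongs to the theory of \cite{GLS,BKT}, and simple objects of such categories were studied in \cite{En}. A different geometric model for diagonal coinvariants, by affine Springer fibers, appears in \cite{CO}.

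The paper has three further sections. In Section 2, we give a presentation of $W(\lambda)$ over a nilpotent subalgebra. In Section 3, we prove the geometric realization. In Section 4, we compute characters in type $A$ and treat commuting matrices.

\section{Weyl modules and their defining relations}

In this section, we define the modules $W(\lambda)$ and record two facts about them: a degree bound and a presentation.

We work over $\C$, and $\N$ is the set of nonnegative integers. Let $\g=\n_-\oplus\h\oplus\n_+$ be a simple Lie algebra of type $ADE$ other than $\fsl_2$. Let $e_i,h_i,f_i$ $(i\in I)$ be its Chevalley generators, $\theta$ its highest root, and $\fb=\h\oplus\n_+$. Set $\hat I=I\cup\{0\}$. Let $\hat Q=\bigoplus_{i\in\hat I}\Z\alpha_i$ be the affine root lattice, $\hat Q_+$ its positive cone, and $\delta=\alpha_0+\theta$. The form $(\cdot,\cdot)$ on $\hat Q$ is even and positive semidefinite, and it vanishes on $(\beta,\beta)$ only for $\beta\in\Z\delta$. We write $\beta=\sum\beta_i\alpha_i$. Fix a dominant weight $\lambda\ne0$ and set $\lambda_i=\lambda(h_i)$.

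\begin{de}
The {\em Weyl module} $W(\lambda)$ is the $\g[x,y]$-module generated by a vector $w$ with the relations
\[
\n_+[x,y]w=0,\qquad (h\otimes p)w=\lambda(h)p(0,0)w,\qquad f_i^{\lambda_i+1}w=0
\]
for $h\in\h$, $p\in\C[x,y]$ and $i\in I$.
\end{de}

Set
\[
\n=\n_-[y]\oplus(\g\otimes x\C[x,y]),\qquad \mathfrak m=\fb\otimes x\C[x,y]\subset\n .
\]
The Lie algebra $\n$ is generated by the elements
\[
u_{i,b}=f_i\otimes y^b\quad(i\in I),\qquad u_{0,b}=e_\theta\otimes xy^b\qquad(b\in\N).
\]
It is graded by $\hat Q_+\times\N$ with $\deg u_{i,b}=(\alpha_i,b)$. Thus $g\otimes x^ay^b$ has degree $(a\delta-\gamma,b)$ if $g$ has weight $\gamma$. The module $W(\lambda)=U(\n)w$ inherits this grading, and we denote its components by $W(\lambda)_{\beta,b}$. The vectors of $W(\lambda)_{\beta,b}$ have weight $\lambda-\beta|_\h$, $x$-degree $\beta_0$ and $y$-degree $b$.

Define a linear form $k:\hat Q\to\Z$ by
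\begin{equation}\label{defk}
k(\alpha_i)=\lambda_i\quad(i\in I),\qquad k(\delta)=-1.
\end{equation}

We first recall the case of $\fsl_2[y]$. Write $e_{(b)},h_{(b)},f_{(b)}$ for $e\otimes y^b,h\otimes y^b,f\otimes y^b$. For $m\in\N$, let $\C[f_{(0)},f_{(1)},\dots]v$ be the module induced from a vector $v$ with $e_{(b)}v=0$ and $h_{(b)}v=\delta_{b,0}mv$. Let $N(m)$ be the submodule generated by $f_{(0)}^{m+1}v$. The quotient by $N(m)$ has dimension $2^m$ \cite{CP}. Garland's identity (see \cite[Lemma 1.3]{CP}) gives
\begin{equation}\label{garland}
\frac{e_{(1)}^{s}}{s!}\,\frac{f_{(0)}^{s+a}}{(s+a)!}\,v=\frac{(-1)^s}{a!}\sum_{b_1+\cdots+b_a=s}f_{(b_1)}\cdots f_{(b_a)}v .
\end{equation}
Identify the span of the products of $a$ factors with $\C[y_1,\dots,y_a]^{S_a}$ by
\begin{equation}\label{symm}
f_{(b_1)}\cdots f_{(b_a)}v\mapsto\sum_{\sigma\in S_a}y_{\sigma(1)}^{b_1}\cdots y_{\sigma(a)}^{b_a}.
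\end{equation}

\begin{lem}\label{sl2}
Under (\ref{symm}), the $a$-th component of $N(m)$ is the kernel of the natural surjection $\C[y_1,\dots,y_a]^{S_a}\to H^*(\Gr(a,m))$.
\end{lem}

\begin{proof}
The kernel is the ideal generated by the complete symmetric polynomials of degrees $s>m-a$. The component of $N(m)$ is an ideal, since $h_{(b)}$ acts as $-2\sum y_j^b$ for $b>0$. It contains these generators by (\ref{garland}). Equality follows from $\sum_a\binom ma=2^m$.
\end{proof}

\begin{lem}\label{bound}
If $\beta\ne0$ and $b\ge k(\beta)$, then $W(\lambda)_{\beta,b}=0$.
\end{lem}

\begin{proof}
Let $\alpha$ be a positive root of $\g$ and set $m=\lambda(h_\alpha)=k(\alpha)$. As $W(\lambda)$ is $\g$-integrable, $f_\alpha^{m+1}w=0$. By (\ref{garland}) with $a=1$, we have $(f_\alpha\otimes p^m)w=0$ for each linear form $p$ in $x,y$. The polynomials $p'$ with $(f_\alpha\otimes p')w=0$ form an ideal, because of the action of $\h[x,y]$. Hence $(f_\alpha\otimes x^ay^b)w=0$ for $a+b\ge m$.

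By the P-B-W theorem, $W(\lambda)$ is therefore spanned by products of the remaining $f_\alpha\otimes x^ay^b$, applied to $w$. Each such factor has degree $(\alpha+a\delta,b)$ with $b<m-a=k(\alpha+a\delta)$. Adding these inequalities proves the lemma.
\end{proof}

For $i\in I$, let $N_i\subset\C[u_{i,0},u_{i,1},\dots]\subset U(\n)$ be the copy of $N(\lambda_i)$.

\begin{prop}\label{presentation}
The annihilator of $w$ in $U(\n)$ is the left ideal generated by $\mathfrak m$ and the $N_i$ for $i\in I$.
\end{prop}

\begin{proof}
The module defined by the first two relations of $W(\lambda)$ is $U(\n)/U(\n)\mathfrak m$. Denote its generator by $\tilde w$. Since $\g[x,y]=\n\oplus\fb[y]$, the $\g[x,y]$-submodule generated by $f_i^{\lambda_i+1}\tilde w$ is $U(\n)U(\fb[y])f_i^{\lambda_i+1}\tilde w$. It contains $N_i\tilde w$. On the other hand, $N_i\tilde w$ is stable under $\fb[y]$: on it, $e_j\otimes y^b$ acts as zero for $j\ne i$, and $(\ker\alpha_i)[y]$ acts by scalars. So this submodule equals $U(\n)N_i\tilde w$.
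\end{proof}

\section{Realization of Weyl modules by quiver Grassmannians}

In this section, we construct the module $T$, express $W(\lambda)$ through a Hall algebra, and prove the main theorem.

Let $\Pi$ be the preprojective algebra of the affine Dynkin diagram with vertex set $\hat I$. Unless stated otherwise, a {\em module} is a finite-dimensional nilpotent $\Pi$-module. The simple modules are denoted by $S_i$, and dimension vectors are elements of $\hat Q_+$. We write $k(N)$ for $k(\dv N)$, and $\soc_iN$ for the $S_i$-isotypic part of the socle of $N$. By \cite{CB},
\begin{equation}\label{CBf}
\dim\Ext^1(M,N)=\dim\Hom(M,N)+\dim\Hom(N,M)-(\dv M,\dv N).
\end{equation}
In the category of locally nilpotent $\Pi$-modules, $S_i$ has an injective hull $\Inj_i$, and $\Hom(N,\Inj_i)=N_i^*$.

The values $-k(\alpha_i)$ define an integral weight of level one of the affine Lie algebra. Modulo $\delta$, it is an extremal weight $\Lambda_j-d$ of a level one integrable module with highest weight $\Lambda_j$. Thus
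\begin{equation}\label{dj}
k(\beta)=(d,\beta)-\beta_j,\qquad (d,d)=2d_j ,
\end{equation}
and $d\ne0$ because $\lambda\neq0$. The module $\Inj_j$ has a submodule of dimension vector $d$ (see \cite{Na,ST}). Its dual has simple top $S_j$. We fix any module $T$ with top $S_j$ whose dimension vector $d$ satisfies (\ref{dj}).

Let $0\to T\to\Inj^+\to\Inj^-$ be a minimal injective presentation. For a module $N$, the map
\begin{equation}\label{complex}
\Hom(N,\Inj^+)\longrightarrow\Hom(N,\Inj^-)
\end{equation}
has kernel $\Hom(N,T)$. Denote its cokernel by $H^1(N)$. The complex (\ref{complex}) is an exact functor of $N$. The multiplicities of $\Inj_i$ in $\Inj^+$ and $\Inj^-$ are $\dim\Hom(S_i,T)$ and $\dim\Ext^1(S_i,T)$. By (\ref{CBf}) and (\ref{dj}) their difference is $k(\alpha_i)$, so
\begin{equation}\label{euler}
\dim\Hom(N,T)-\dim H^1(N)=k(N).
\end{equation}

Let $\cF$ be the class of modules $N$ such that $k(N')>0$ for every nonzero submodule $N'\subset N$. It is closed under submodules and extensions. The next lemma is a standard argument of $\tau$-tilting theory (cf. \cite{BST}).

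\begin{lem}\label{lemT}
We have $T\in\cF$ and $\Inj^+=\bigoplus_{i\in I}\Inj_i^{\oplus\lambda_i}$. Furthermore, $H^1(N)=0$ for all $N\in\cF$.
\end{lem}

\begin{proof}
As $T$ is generated by one vector of $T_j$, we have $\dim\End(T)\le d_j=k(T)$. So $H^1(T)=0$ by (\ref{euler}). The vanishing of $H^1$ passes to direct sums and to submodules. For $0\ne N'\subset T$ we get $k(N')=\dim\Hom(N',T)>0$, so $T\in\cF$. If $S_i$ embeds in $T$, this gives $\dim\Hom(S_i,T)=k(\alpha_i)$. Otherwise $k(\alpha_i)\le0$ by (\ref{euler}). Since $k(\alpha_0)<0$, this determines $\Inj^+$.

Let $N\in\cF$, and let $N'$ be the intersection of the kernels of all maps $N\to T$. Then $N/N'$ embeds in a sum of copies of $T$, so $H^1(N/N')=0$. Hence every map $N'\to T$ extends to $N$, and is therefore zero. By (\ref{euler}), $k(N')\le0$. Thus $N'=0$ and $H^1(N)=0$.
\end{proof}

\begin{de}
A nonzero module $K\in\cF$ is {\em minimal} if every nonzero map from $K$ to a module in $\cF$ is injective.
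\end{de}

\begin{lem}\label{minimal}
(a) If $K$ is minimal, then $\End(K)=\C$ and $\Ext^1(K,K)=0$. In particular, the orbit of $K$ is open in the variety of modules, and each dimension vector carries only finitely many minimal modules.

(b) Let $N\in\cF$ and let $f:N\to T$ be a non-injective map. Among the nonzero submodules of $\ker f$ with the least value of $k$, let $K$ be one of the greatest dimension. Then $K$ is minimal and $N/K\in\cF$.
\end{lem}

\begin{proof}
(a) Nonzero endomorphisms of $K$ are invertible, so $\End(K)=\C$. Since $k(K)>0$, the vector $\dv K$ is not a multiple of $\delta$. So $(\dv K,\dv K)\ge2$, and (\ref{CBf}) gives $\Ext^1(K,K)=0$.

(b) The image of a nonzero map from $K$ to a module in $\cF$ has $k>0$. Its kernel thus has a smaller value of $k$ than $K$, and must be zero. If $K\subsetneq K'\subset\ker f$, then $k(K')>k(K)$, so $(\ker f)/K\in\cF$. Finally, $N/\ker f$ embeds in $T$, and $\cF$ is closed under extensions.
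\end{proof}

Next, we introduce the homology that we use. Let $\cY$ be a variety, or the quotient stack of a variety by a product of general linear groups. Its Borel--Moore homology $H_m(\cY)$ has Hodge weights $\ge-m$. Set
\[
A_m(\cY)=W_{-m}H_m(\cY),\qquad A(\cY)=\bigoplus_mA_m(\cY).
\]
The following properties are standard consequences of \cite{De}. For stacks they follow by approximating classifying spaces.
\begin{enumerate}
\item[(A1)] If $Z\subset\cY$ is closed, then $A(Z)\to A(\cY)\to A(\cY\setminus Z)\to0$ is exact.
\item[(A2)] A proper representable surjection induces a surjection on $A$.
\item[(A3)] $A(\cY\times\cY')=A(\cY)\otimes A(\cY')$, and pullback to a vector bundle, or to a vector bundle stack, is an isomorphism on $A$.
\end{enumerate}
Chern classes and refined Gysin maps preserve $A$. We shall use (A1) repeatedly in the following form. If $\emptyset=Z_0\subset Z_1\subset\cdots\subset Z_t=Z$ are closed, and for each $l$ we have classes on $Z_l$ whose restrictions span $A(Z_l\setminus Z_{l-1})$, then the images of all these classes span $A(Z)$.

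Let $\cM_\beta$ be the stack of modules of dimension vector $\beta$, and set $\cH_\beta=H_*(\cM_\beta)$ and $\cH=\bigoplus_\beta\cH_\beta$. Let $\cE$ be the stack of pairs $N'\subset N$ with dimension vectors $\tau$ and $\beta$. We have maps
\[
\cM_\tau\times\cM_{\beta-\tau}\xleftarrow{\ q\ }\cE\xrightarrow{\ p\ }\cM_\beta,\qquad q(N'\subset N)=(N',N/N'),
\]
where $p$ is proper and representable. The Hall product \cite{SV,YZ} is
\[
c''\ast c'=\pm\,p_*q^!(c'\otimes c'').
\]
Here $q^!$ is the refined pullback defined by the complex $\mathrm{RHom}(N/N',N')[1]$, and the sign depends only on $\tau$ and $\beta$. The obstruction space is $\Ext^2(N/N',N')=\Hom(N',N/N')^*$. Over the open locus where it vanishes, $q$ is a vector bundle stack and $q^!$ is the ordinary pullback.

Let $\hat\n$ be the subalgebra generated by the $u_{i,b}$ in the universal central extension of $\g\otimes\C[x^{\pm1},y]$. It is a central extension of $\n$ whose kernel lies in the degrees $m\delta$ with $m>0$. We use the following known result.

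\begin{thm}[\cite{DPSSV}]\label{hall}
For a suitable choice of signs in the product, there is an algebra isomorphism $U(\hat\n)\to\cH$ sending $u_{i,b}$ to $c_1(N_i)^b\cap[\cM_{\alpha_i}]$.
\end{thm}

In \cite{DPSSV} the torus-equivariant Hall algebra is identified with one half of the affine Yangian, and its associated graded algebra with $U(\hat\n)[\varepsilon_1,\varepsilon_2]$; see Theorems II.6.3 and III.2.11 there. The equivariant algebra is free over $\C[\varepsilon_1,\varepsilon_2]$ \cite{SV}, and Theorem \ref{hall} is the specialization $\varepsilon_1=\varepsilon_2=0$.

We identify $\cH$ with $U(\hat\n)$. The generators are algebraic classes, so $\cH_\beta=A(\cM_\beta)$. The component of degree $(\beta,b)$ lies in homological degree $-(\beta,\beta)-2b$. For $\beta=a\alpha_i$, the stack $\cM_\beta$ is the classifying stack of $\GL_a$, and the identification is (\ref{symm}) up to sign. Indeed, the obstruction bundle on the flag variety is its cotangent bundle.

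Let $\cB_\beta\to\cM_\beta$ be the vector bundle of pairs $(N,\iota)$ with $\iota\in\Hom(N,\Inj^+)$. By Lemma \ref{lemT}, $\iota$ amounts to linear maps $\iota_i:N_i\to\C^{\lambda_i}$ for $i\in I$. We identify $A(\cB_\beta)$ with $\cH_\beta$. Let $\cF_\beta\subset\cM_\beta$ be the open substack of modules in $\cF$, and define the open substack
\[
\cL_\beta=\{(N,\iota)\in\cB_\beta\mid N\in\cF\text{ and }\iota\text{ is injective}\}.
\]

For a closed substack $D\subset\cB_\tau$, let $\widetilde D$ be the stack of triples $(N'\subset N,\iota)$ with $(N,\iota)\in\cB_\beta$ and $(N',\iota|_{N'})\in D$. It has maps $p:\widetilde D\to\cB_\beta$, which is proper, and $q:\widetilde D\to D\times\cM_{\beta-\tau}$. Restriction from $N$ to $N'$ is onto for maps to $\Inj^+$. So $\widetilde D$ is, locally on the base, an affine space bundle over the base change of $\cE$, and $q^!$ is defined on it.

\begin{lem}\label{support}
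For $c'\in A(D)$ and $c''\in\cH_{\beta-\tau}$, the class $p_*q^!(c'\otimes c'')\in A(p(\widetilde D))$ has image $\pm c''\ast\bar c'$ in $\cH_\beta$, where $\bar c'\in\cH_\tau$ is the image of $c'$. Suppose that $O\subset p(\widetilde D)$ is open and that $\Hom(N',N/N')=0$ at all points of $p^{-1}(O)$. Then the restrictions of these classes span $A(O)$.
\end{lem}

\begin{proof}
The first assertion holds because $q^!$ commutes with proper pushforward and smooth pullback. For the second, $p^{-1}(O)$ is open in an affine bundle over a vector bundle stack over an open substack of $D\times\cM_{\beta-\tau}$. By (A1) and (A3), the classes $q^!(c'\otimes c'')$ span $A(p^{-1}(O))$. Now apply (A2).
\end{proof}

\begin{prop}\label{first}
The surjections $\cH\to W(\lambda)$, $c\mapsto cw$, and $\cH\to\bigoplus_\beta A(\cL_\beta)$ have the same kernel.
\end{prop}

\begin{proof}
A map $\iota$ is injective if and only if it is injective on the socle, and $\soc_0N=0$ for $N\in\cF$. So the complement of $\cL_\beta$ in $\cB_\beta$ is the union of the closed substacks
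\[
C=\{N\notin\cF\},\qquad Z_i=\{\iota\text{ is not injective on }\soc_iN\}\quad(i\in I).
\]
By (A1) and (A2), the second kernel is the sum of the images of $A(C)$ and of the $A(Z_i)$.

List the vectors $\tau$ with $0\ne\tau\le\beta$ and $k(\tau)\le0$ as $\tau_1,\tau_2,\dots$, so that $k$ increases and, for equal $k$, the total dimension decreases. Let $C_l$ be the closed locus where $N$ has a submodule of dimension vector $\tau_{l'}$ for some $l'\le l$. Suppose that $N'\subset N$ has dimension vector $\tau_l$ and that we are outside $C_{l-1}$. Then $N'$ minimizes $k$ among all submodules of $N$, and has the greatest dimension among the minimizers. So every quotient of $N'$ has $k\le0$, and every nonzero submodule of $N/N'$ has $k>0$. Hence $\Hom(N',N/N')=0$. Lemma \ref{support} with $D=\cB_{\tau_l}$ shows that the image of $A(C)$ is $\sum_l\cH_{\beta-\tau_l}\ast\cH_{\tau_l}$.

Filter $Z_i$ by the closed substacks $Z_{i,a}$ where $\dim\soc_iN\ge a$. Let $D\subset\cB_{a\alpha_i}$ be the locus where $\iota$ is not injective. Then $p(\widetilde D)=Z_{i,a}$. Outside $Z_{i,a+1}$ we have $N'=\soc_iN$, and $\Hom(N',N/N')=0$ because $\Ext^1(S_i,S_i)=0$. The complement of $D$ is $\Gr(a,\lambda_i)$. By (A1) and Lemma \ref{sl2}, the image of $A(D)$ is the $a$-th component of $N_i$. By Lemma \ref{support}, the image of $A(Z_i)$ is the degree $\beta$ part of $\cH\ast N_i$.

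Thus the second kernel is the left ideal generated by the $N_i$ and by the $\cH_\tau$ with $\tau\ne0$ and $k(\tau)\le0$. All these elements annihilate $w$, by Lemma \ref{bound} and Proposition \ref{presentation}. Conversely, $\mathfrak m$ and the kernel of $\hat\n\to\n$ lie in degrees $m\delta$ and $m\delta-\alpha$, with $m>0$ and $\alpha$ a positive root of $\g$. In these degrees $k<0$. So the left ideal contains the annihilator of $w$, by Proposition \ref{presentation}.
\end{proof}

The following vanishing is the key to the comparison with $\Gr_\beta(T)$.

\begin{lem}\label{vanish}
Let $K$ be minimal. Let $P_K\subset\mathbb P(\Hom(K,\Inj^+))$ be the open set of injective maps, and let $\xi=c_1(\cO(1))$. Then $\xi^{k(K)}=0$ in $H^*(P_K)$.
\end{lem}

\begin{proof}
Set $\kappa=\dv K$. By Lemma \ref{minimal}(a), $P_K$ is the open substack of $\cL_\kappa$ where $N\simeq K$, up to nilpotents, and $(\kappa,\kappa)=2$. Its dimension is the rank of $\cB_\kappa$ minus one. Proposition \ref{first} and (A1) therefore give surjections
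\[
W(\lambda)_{\kappa,b}\longrightarrow A_{2(\dim P_K-b)}(P_K).
\]
For $b=k(K)$ the source is zero by Lemma \ref{bound}, and the target contains $\xi^{b}\cap[P_K]$. Since $P_K$ is smooth, Poincar\'e duality finishes the proof.
\end{proof}

By Lemma \ref{lemT}, the map (\ref{complex}) is surjective over $\cF_\beta$. Its kernel is a vector subbundle $\cP_\beta\subset\cB_\beta|_{\cF_\beta}$ of rank $k(\beta)$, with fiber $\Hom(N,T)$. Since $T\in\cF$, the open substack of injective maps in $\cP_\beta$ is
\[
\cP_\beta\cap\cL_\beta=\Gr_\beta(T).
\]
So there is a surjection
\begin{equation}\label{toGr}
\cH_\beta\to A(\cF_\beta)\simeq A(\cP_\beta)\to A(\Gr_\beta(T)).
\end{equation}

We can now prove the main result.

\begin{thm}\label{main}
The map (\ref{toGr}) induces isomorphisms
\[
W(\lambda)_{\beta,b}\simeq A_{2k(\beta)-(\beta,\beta)-2b}(\Gr_\beta(T))\qquad(\beta\in\hat Q_+,\ b\in\N),
\]
and these exhaust $A(\Gr_\beta(T))$.
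\end{thm}

\begin{proof}
By Proposition \ref{first}, it suffices to show that the maps from $A(\cF_\beta)$ to $A(\cL_\beta)$ and to $A(\Gr_\beta(T))$ have the same kernel. The second map is the first one followed by the Gysin pullback along $\cP_\beta\subset\cB_\beta|_{\cF_\beta}$. This gives one inclusion.

The kernel of the second map is the image of $A(Z)$, where $Z\subset\cP_\beta$ is the locus of pairs $(N,f)$ with $f$ not injective. We first find classes that span $A(Z)$.

For a minimal module $K$, let $\cG_K$ be the stack of pairs $(N,[g])$ with $N\in\cF_\beta$ and $[g]\in\mathbb P(\Hom(K,N))$. It is closed in a projective bundle over $\cF_\beta$, so the projection $\pi:\cG_K\to\cF_\beta$ is proper. Set $\xi=c_1(\cO(1))$. Each $g$ is injective, and $\dim\Hom(K,T)=k(K)$. On $\cP_\beta\times_{\cF_\beta}\cG_K$ consider the section
\[
\sigma(N,f,[g])=f\circ g\quad\text{of the bundle}\quad\Hom(K,T)\otimes\cO(1).
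\]
Let $Z_K$ be its zero locus. It maps properly to $Z$. For $c\in A(\cG_K)$, pull $c$ back to $\cP_\beta\times_{\cF_\beta}\cG_K$ and apply the localized Euler class of $\sigma$. We obtain a class $\sigma^!c\in A(Z_K)$, whose image in $A(\cP_\beta)\simeq A(\cF_\beta)$ is
\begin{equation}\label{relation}
\pi_*(\xi^{k(K)}\cap c).
\end{equation}
Over the open substack $\cG_K^\circ$ where $N/g(K)\in\cF$, the map $\Hom(N,T)\to\Hom(K,T)$ is onto, since $H^1(N/g(K))=0$. So over $\cG_K^\circ$ the locus $Z_K$ is a vector bundle, and $\sigma^!c$ is the pullback of $c$.

List the minimal modules of dimension vector at most $\beta$ as $K^1,\dots,K^t$, so that $k$ increases and, for equal $k$, the dimension decreases. Let $Z_l\subset Z$ be the union of the images of $Z_{K^1},\dots,Z_{K^l}$. It is closed, and $Z_t=Z$ by Lemma \ref{minimal}(b).

Let $(N,f)\in Z_l\setminus Z_{l-1}$. Then $K^l$ embeds in $\ker f$. The submodule chosen in Lemma \ref{minimal}(b) is isomorphic to some $K^{l'}$ with $l'\ge l$. By its extremal property, it has the same value of $k$ and the same dimension as $K^l$. Hence Lemma \ref{minimal}(b) applies to {\em every} copy of $K^l$ in $\ker f$. This says that the preimage of $Z_l\setminus Z_{l-1}$ in $Z_{K^l}$ lies over $\cG^\circ_{K^l}$. By (A1)--(A3), the images of the classes $\sigma^!c$ span $A(Z_l\setminus Z_{l-1})$. Consequently, the kernel of $A(\cF_\beta)\to A(\Gr_\beta(T))$ is spanned by the classes (\ref{relation}).

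It remains to pull (\ref{relation}) back along the smooth map $\cL_\beta\to\cF_\beta$. By base change, the result is the pushforward of a class of the form $\xi^{k(K)}\cap c'$ on $\cL_\beta\times_{\cF_\beta}\cG_K$. On this stack both $\iota$ and $g$ are injective. So there is a morphism
\[
\cL_\beta\times_{\cF_\beta}\cG_K\to P_K,\qquad(N,\iota,[g])\mapsto[\iota\circ g],
\]
which pulls $\cO(1)$ back to $\cO(1)$. By Lemma \ref{vanish}, $\xi^{k(K)}=0$ on $\cL_\beta\times_{\cF_\beta}\cG_K$. Thus (\ref{relation}) maps to zero in $A(\cL_\beta)$, which proves the other inclusion.

The formula for the degree follows because $\cP_\beta$ has rank $k(\beta)$.
\end{proof}

\section{Characters in type $A$ and nilpotent commuting matrices}

In this section, we apply Theorem \ref{main} to $\g=\fsl_r$ with $r\ge3$. We first count the dimension of the homology, and then turn to the ring $R_n$.

Write $\lambda=\omega_{\mu_1}+\cdots+\omega_{\mu_n}$ with $r>\mu_1\ge\cdots\ge\mu_n>0$, and set $m_s=\mu_1+\cdots+\mu_s$. Give the monomial $z_1^iz_2^l$ the {\em color} $i-l-m_n\in\Z/r\Z$. A $\Pi$-module is the same as a $\Z/r\Z$-graded $\C[z_1,z_2]$-module in which $z_1$ and $z_2$ have degrees $1$ and $-1$. Set
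\[
\fa=\big(z_1^{m_n-m_s}z_2^{rs-m_s}\mid0\le s\le n\big),\qquad T=\C[z_1,z_2]/\fa .
\]
The $n+1$ minimal generators of $\fa$ all have color $0$.

\begin{lem}\label{paths}
The module $T$ satisfies (\ref{dj}). The monomial ideals $J\supset\fa$ correspond bijectively to the sequences $(H_1,\dots,H_n)$ of subsets of $\{1,\dots,r\}$ with $(|H_1|,\dots,|H_n|)\ge\mu$. If $\beta=\dv J/\fa$, then
\[
\lambda-\beta|_\h=\sum_s\sum_{c\in H_s}\epsilon_c,\qquad\beta_0=\sum_s\big(|H_1|+\cdots+|H_s|-m_s\big),
\]
where $\epsilon_1,\dots,\epsilon_r$ are the weights of $\C^r$.
\end{lem}

\begin{proof}
Encode a monomial ideal $J\supset\fa$ by the boundary of its Young diagram. This is a path from $(m_n,0)$ to $(0,rn-m_n)$ with steps $L=(-1,0)$ and $U=(0,1)$. Cut it into $n$ blocks of $r$ steps, and label the steps of each block $r,r-1,\dots,1$ in order. Let $H_s$ be the set of labels of the steps $L$ in block $s$. The ideal contains the $s$-th generator of $\fa$ if and only if $|H_1|+\cdots+|H_s|\ge m_s$. This gives the bijection.

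For $\fa$ itself, $H_s=\{1,\dots,\mu_s\}$. Removing a box of color $c$ from a diagram moves a step $L$ from label $c$ to label $c+1$ if $c\ne0$. If $c=0$, it moves a step $L$ from label $r$ to label $1$ of the preceding block. The two formulas follow.

The socle of $T$ has one monomial of each color $\mu_1,\dots,\mu_n$. Also, $\dim\Ext^1(S_i,T)=\dim\Ext^1(T,S_i)$ is the number of minimal generators of $\fa$ of color $i$. By (\ref{CBf}), the form $(d,\beta)-\beta_j$ takes the value $\lambda_i$ on $\alpha_i$ for $i\in I$, and the value $-n-1$ on $\alpha_0$. So it equals $k$. Finally, since the $\mu_s$ decrease, the boundary of the diagram of $\fa$ has no step $U$ followed $r$ steps later by a step $L$. So this diagram is an $r$-core, which is equivalent to $(d,d)=2d_j$ (see \cite[Section 2.7]{JK}).
\end{proof}

\begin{de}
We call $\lambda$ {\em nearly rectangular} if $\mu_2,\dots,\mu_{n-1}$ are all equal, with at most one exception which differs from the others by $1$.
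\end{de}

There is no condition on $\mu_1$ and $\mu_n$. Every weight $n\omega_m$, and every weight with $n\le3$, is nearly rectangular.

\begin{lem}\label{paving}
Let $\lambda$ be nearly rectangular. Then $\Gr_\beta(T)$ has a paving by affine spaces, indexed by the monomial ideals $J\supset\fa$ with $\dv J/\fa=\beta$. Its cohomology ring is generated by the Chern classes of the tautological bundles $N_i$.
\end{lem}

\begin{proof}
We first find real numbers $0<\rho<r$ and $c$ such that
\begin{equation}\label{line}
m_s\le\rho s+c\quad(0\le s\le n),\qquad\rho s+c<m_s+1\quad(0<s<n).
\end{equation}
If $n=1$, take the line through $(0,0)$ and $(1,m_1)$. If $n\ge2$ and there is no exception, take the line through $(1,m_1)$ with slope $\mu_2$. If $\mu_2$ is the exception, take the line through $(2,m_2)$ with slope slightly greater than $\mu_3$. If $\mu_{n-1}$ is the exception, take the line through $(n-2,m_{n-2})$ with slope slightly less than $\mu_{n-2}$. After raising the line a little, we may perturb $\rho$ to be irrational.

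Give $z_1$ the weight $r-\rho$ and $z_2$ the weight $\rho$. The monomials of color $0$ are $z_1^{m_n-a}z_2^{rs-a}$ with $s\in\Z$ and $a\le\min(m_n,rs)$. Such a monomial has weight $(r-\rho)m_n+r(\rho s-a)$. It lies outside $\fa$ exactly when $0<s<n$ and $a>m_s$. By (\ref{line}), it lies in $\fa$ if and only if $\rho s-a\ge-c$. So, among the monomials of color $0$, those in $\fa$ have greater weight than all the others.

Let $J$ be a $\Z/r\Z$-graded ideal of finite colength supported at the origin, and let $\mathrm{in}(J)$ be its ideal of terms of lowest weight. We claim that $J\supset\fa$ if and only if $\mathrm{in}(J)\supset\fa$. One direction is clear. Suppose that $\mathrm{in}(J)\supset\fa$. Each monomial of color $0$ in $\fa$ is then congruent modulo $J$ to a combination of monomials of color $0$ and greater weight, and these lie in $\fa$. As $J$ contains all monomials of large weight, descending induction shows that it contains every monomial of color $0$ in $\fa$. These generate $\fa$, and the claim follows.

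The ideals supported at the origin with a given initial ideal form a Bia{\l}ynicki-Birula cell of the Hilbert scheme of the plane \cite{ES}. It is an affine space on which $\Z/r\Z$ acts linearly, so its fixed locus is an affine space too. Let $\mathfrak M$ be the component of the $\Z/r\Z$-fixed locus of the Hilbert scheme where $\dv\C[z_1,z_2]/J=d-\beta$. It is a Nakajima quiver variety, and it is homotopy equivalent to its subvariety $\mathfrak L$ of ideals supported at the origin. The fixed cells pave $\mathfrak L$. By the claim, $\Gr_\beta(T)$ is a closed union of these cells.

It follows that $H^*(\mathfrak M)=H^*(\mathfrak L)\to H^*(\Gr_\beta(T))$ is onto. By \cite{MN}, $H^*(\mathfrak M)$ is generated by the Chern classes of the tautological bundles. These restrict to $T_i/N_i$, and $T_i$ is a trivial bundle.
\end{proof}

A variety with an affine paving has $A=H_*$, with a basis indexed by the cells. Theorem \ref{main} and Lemmas \ref{paths} and \ref{paving} now give the following, where $\mathsf e_a$ is the character of $\Lambda^a\C^r$ and $q$ records the $x$-degree.

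\begin{thm}\label{character}
If $\lambda$ is nearly rectangular, then $W(\lambda)\simeq\bigoplus_\beta H_*(\Gr_\beta(T))$ and
\[
\mathrm{ch}_qW(\lambda)=\sum_{a\ge\mu}q^{\sum_s(a_1+\cdots+a_s-m_s)}\,\mathsf e_{a_1}\cdots\mathsf e_{a_n}.
\]
In particular, the Feigin--Loktev formula (\ref{FL}) holds for $\lambda$.
\end{thm}

\begin{rem}
{\em (a) Take $r=n$ and $\lambda=n\omega_1$. The zero weight space of $W(\lambda)$ is the space of diagonal coinvariants of $S_n$ \cite{FL1}. By Theorem \ref{character}, its dimension is the number of ordered partitions $(H_1,\dots,H_n)$ of $\{1,\dots,n\}$, with empty blocks allowed, such that $|H_1|+\cdots+|H_s|\ge s$. These are the parking functions, and there are $(n+1)^{n-1}$ of them. This recovers the theorem of \cite{H}.

(b) For every $\lambda$, Lemma \ref{paths} shows that the right side of (\ref{FL}) is the Euler characteristic of $\bigsqcup_\beta\Gr_\beta(T)$. By Theorem \ref{main}, $A(\Gr_\beta(T))$ lies in even degrees. So (\ref{FL}) holds whenever $A(\Gr_\beta(T))=H_*(\Gr_\beta(T))$ for all $\beta$. We do not know this in general.}
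\end{rem}

Now we turn to commuting matrices. Set $U=\C^n$, $V=\C^r$ and $G=\GL(U)$. For $0<m<r$, set
\[
F=\Lambda^{mn}(V\otimes U)\otimes{\det}^{-m},\qquad M=(F\otimes R_n)^{G}.
\]
Let $g\otimes p\in\fgl(V)[x,y]$ act on the exterior algebra $\Lambda(V\otimes U)\otimes R_n$ as the derivation extending $g\otimes p(X,Y)$. As $X$ and $Y$ commute over $R_n$, this makes $M$ a $\fgl(V)[x,y]$-module. For a $G$-module $E$, set $E_{\ge0}=\bigoplus_{a\ge0}E_a$. This is the sum of the weight spaces whose weights are sums of positive roots of $G$, including the zero weight.

\begin{lem}\label{quotient}
As an $\fsl_r[x,y]$-module, $M$ is a bigraded quotient of $W(n\omega_m)$.
\end{lem}

\begin{proof}
Let $u_1,\dots,u_n$ and $v_1,\dots,v_r$ be the standard bases of $U$ and $V$. For $v'_s\in V$ and $p_s\in\C[x,y]$, the element
\[
\sum_{\sigma\in S_n}\mathrm{sgn}(\sigma)\,(v'_1\otimes p_1(X,Y)u_{\sigma(1)})\wedge\cdots\wedge(v'_n\otimes p_n(X,Y)u_{\sigma(n)})
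\]
depends symmetrically on the $v'_s\otimes p_s$. By the first fundamental theorem of invariant theory, $M$ is spanned by products of $m$ such elements, multiplied by traces of words in $X,Y$. The traces of nonempty words vanish in $R_n$. So we obtain a surjection of $\fgl(V)[x,y]$-modules
\[
\big(\mathrm{Sym}^n(V[x,y])\big)^{\otimes m}\to M .
\]
The image of $U(\fgl(V)[x,y])$ in $(\End(V)[x,y])^{\otimes mn}$ is the algebra of all symmetric tensors, so it contains every $g^{\otimes mn}$. Since $gv_1,\dots,gv_m$ can be arbitrary elements of $V[x,y]$, the source is generated by $v_1^n\otimes\cdots\otimes v_m^n$. Thus $M$ is generated by
\[
w'=\bigwedge_{i=1}^m\big((v_i\otimes u_1)\wedge\cdots\wedge(v_i\otimes u_n)\big).
\]
We have $(E_{il}\otimes p)w'=0$ for $i<l$. For $i\le m$ we have $(E_{ii}\otimes p)w'=\tr\,p(X,Y)\,w'=np(0,0)w'$, and for $i>m$ this vector is zero. In particular, the center of $\fgl(V)[x,y]$ acts on $M$ by scalars. As $M$ is $\fsl_r$-integrable, $w'$ satisfies all the relations of $W(n\omega_m)$.
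\end{proof}

The lower bound that matches this comes from the deformation $[y,x]=\hbar x$ used in \cite{FL2}.

\begin{lem}\label{lower}
For every finite-dimensional rational $G$-module $E$, we have $\dim(E\otimes R_n)^G\ge\dim E_{\ge0}$.
\end{lem}

\begin{proof}
Let $\widetilde R$ be the quotient of $\C[\fgl_n\times\fgl_n][\hbar]$ by the homogeneous relations
\[
[Y,X]=\hbar X,\qquad\tr(X^aY^b)=0\quad(a>0),\qquad\tr(Y^b)=\hbar^b\sum_{s=0}^{n-1}s^b\quad(b>0).
\]
Then $\widetilde R/\hbar\widetilde R=R_n$. By the graded Nakayama lemma and exactness of invariants,
\[
\dim(E\otimes R_n)^G\ge\dim\big(E\otimes\widetilde R/(\hbar-1)\widetilde R\big)^G .
\]
At $\hbar=1$ the relations hold on the closed variety of pairs such that $Y$ is conjugate to $\mathrm{diag}(n-1,\dots,1,0)$ and $[Y,X]=X$. This variety is $G\times_{G_0}\mathfrak u$, where $G_0$ is the diagonal torus and $\mathfrak u$ is the sum of the simple root spaces. Its space of covariants is $(E\otimes\C[\mathfrak u])^{G_0}\simeq E_{\ge0}$.
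\end{proof}

We end with the main application.

\begin{thm}\label{commuting}
The ring $R_n$ is an integral domain. For every finite-dimensional rational $\GL_n$-module $E$,
\[
\dim(E\otimes R_n)^{\GL_n}=\dim E_{\ge0}.
\]
\end{thm}

\begin{proof}
Set $\lambda=n\omega_m$. Lemmas \ref{quotient} and \ref{lower} and Theorem \ref{character} give
\[
\dim W(\lambda)\ge\dim M\ge\dim F_{\ge0}=\sum_{a\ge(m,\dots,m)}\prod_s\binom r{a_s}=\dim W(\lambda).
\]
So $M\simeq W(\lambda)$, and Lemma \ref{lower} is an equality for every irreducible constituent of $F$. By skew Howe duality, every irreducible $E$ on which the center of $G$ acts trivially is such a constituent for suitable $m$ and $r$. For the other irreducible $E$, both sides of the formula vanish. This proves the formula.

The variety of $R_n$ is irreducible \cite{Ba}, so it remains to show that the nilradical $\mathfrak N$ of $R_n$ is zero. Suppose not. For suitable $m$ and $r$, the space $M'=(F\otimes\mathfrak N)^G$ is then nonzero. It is stable under $\fgl(V)[x,y]$ and under the group $\GL_2$ acting linearly on $(X,Y)$. Identify $M$ with $\bigoplus_\beta H_*(\Gr_\beta(T))$.

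We first show that $M'$ is stable under the Chern classes of the bundles $N_i$. For $b\ge1$, let $D_{i,b}$ be the cap product with the $b$-th power sum of the Chern roots of $N_i$. Power sums are additive in exact sequences, so $D_{i,b}$ is a derivation of $\cH$. It satisfies $D_{i,b}(u_{l,c})=\delta_{il}u_{l,b+c}$, and it commutes with (\ref{toGr}).

Let $\partial_b$ be the derivation of $R_n$ with $\partial_bX=XY^b$ and $\partial_bY=0$. It is well defined, since it preserves the defining ideal. On $M$ it annihilates $w'$, and
\[
[\partial_b,g\otimes p]=g\otimes y^bx\frac{\partial p}{\partial x}.
\]
Let $\varpi_i\in\h$ be the fundamental coweights, and set $\varpi_0=0$. The operator $\partial_b-\varpi_i\otimes y^b$ annihilates $w'$, and its commutator with $u_{l,c}$ is $\delta_{il}u_{l,b+c}$. Hence it equals $D_{i,b}$ on $M$. In characteristic zero, derivations preserve the nilradical. So $M'$ is stable under all $D_{i,b}$.

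The subspace $M'$ is homogeneous for weights and for both degrees. By Lemma \ref{paving} and the duality between homology and cohomology, $M'$ contains a nonzero vector of $H_0(\Gr_\beta(T))$ for some $\beta$. Let $\nu=\lambda-\beta|_\h$ be its weight, regarded as a weight of $\fgl(V)$. By Theorem \ref{main}, its total degree in $X,Y$ is
\[
\beta_0+k(\beta)-\tfrac12(\beta,\beta)=\tfrac12\big(|\lambda|^2-|\nu|^2\big)=:c(\nu).
\]
Let $M^\nu\subset M$ be the subspace of weight $\nu$ and total degree $c(\nu)$. By the same computation, its component of each $x$-degree is a group $H_0(\Gr_{\beta'}(T))$. By Lemma \ref{paving}, these groups have dimension at most one. So $M^\nu$ is a $\GL_2$-module of degree $c(\nu)$ with weight multiplicities at most one, and it is therefore irreducible. It follows that $M^\nu\subset M'$.

As $M'$ is stable under the Weyl group of $\fgl(V)$, we may assume that $\nu$ is a partition. The $\nu$-weight space of $F$ contains the irreducible $G$-module $E$ with highest weight $\nu^t-(m,\dots,m)$. The height of this weight is
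\[
\sum_s\nu^t_s\Big(\frac{n+1}2-s\Big)=\frac12\Big(mn^2-\sum_i\nu_i^2\Big)=c(\nu).
\]
By Kostant's theorem \cite{Kos}, the largest generalized exponent of $E$ equals this height. So there is a nonzero $E$-valued covariant of degree $c(\nu)$ on the nilpotent cone of $\fgl_n$. Setting $Y=0$ maps $R_n$ onto the reduced coordinate ring of that cone. Thus this covariant lifts to an element of $M^\nu$ that does not lie in $M'$. This contradiction shows that $\mathfrak N=0$.
\end{proof}

\begin{thebibliography}{DPSSV}

\bibitem[Ba]{Ba} V. Baranovsky, The variety of pairs of commuting nilpotent matrices is irreducible, {\em Transform. Groups} {\bf 6} (2001).

\bibitem[BKT]{BKT} P. Baumann, J. Kamnitzer and P. Tingley, Affine Mirkovi\'c--Vilonen polytopes, {\em Publ. Math. IH\'ES} {\bf 120} (2014).

\bibitem[BST]{BST} T. Br\"ustle, D. Smith and H. Treffinger, Wall and chamber structure for finite-dimensional algebras, {\em Adv. Math.} {\bf 354} (2019).

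\bibitem[CO]{CO} E. Carlsson and A. Oblomkov, Affine Schubert calculus and double coinvariants, arXiv:1801.09033.

\bibitem[CFK]{CFK} V. Chari, G. Fourier and T. Khandai, A categorical approach to Weyl modules, {\em Transform. Groups} {\bf 15} (2010).

\bibitem[CP]{CP} V. Chari and A. Pressley, Weyl modules for classical and quantum affine algebras, {\em Represent. Theory} {\bf 5} (2001).

\bibitem[CB]{CB} W. Crawley-Boevey, On the exceptional fibres of Kleinian singularities, {\em Amer. J. Math.} {\bf 122} (2000).

\bibitem[De]{De} P. Deligne, Th\'eorie de Hodge III, {\em Publ. Math. IH\'ES} {\bf 44} (1974).

\bibitem[DPSSV]{DPSSV} D.-E. Diaconescu, M. Porta, F. Sala, O. Schiffmann and E. Vasserot, Cohomological Hall algebras of one-dimensional sheaves on surfaces and Yangians, arXiv:2603.03386.

\bibitem[ES]{ES} G. Ellingsrud and S. A. Str{\o}mme, On the homology of the Hilbert scheme of points in the plane, {\em Invent. Math.} {\bf 87} (1987).

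\bibitem[En]{En} H. Enomoto, Bruhat inversions in Weyl groups and torsion-free classes over preprojective algebras, {\em Comm. Algebra} {\bf 49} (2021).

\bibitem[FL1]{FL1} B. Feigin and S. Loktev, Multi-dimensional Weyl modules and symmetric functions, {\em Comm. Math. Phys.} {\bf 251} (2004).

\bibitem[FL2]{FL2} B. Feigin and S. Loktev, Deformation of Weyl modules and generalized parking functions, {\em Int. Math. Res. Not.} (2004).

\bibitem[FKKS]{FKKS} G. Fourier, T. Khandai, D. Kus and A. Savage, Local Weyl modules for equivariant map algebras with free abelian group actions, {\em J. Algebra} {\bf 350} (2012).

\bibitem[GLS]{GLS} C. Geiss, B. Leclerc and J. Schr\"oer, Kac--Moody groups and cluster algebras, {\em Adv. Math.} {\bf 228} (2011).

\bibitem[H]{H} M. Haiman, Vanishing theorems and character formulas for the Hilbert scheme of points in the plane, {\em Invent. Math.} {\bf 149} (2002).

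\bibitem[JK]{JK} G. James and A. Kerber, {\em The Representation Theory of the Symmetric Group}, Addison-Wesley, 1981.

\bibitem[Ko]{Ko} R. Kodera, Level one Weyl modules for toroidal Lie algebras, arXiv:1908.07132.

\bibitem[KN]{KN} R. Kodera and K. Naoi, Loewy series of Weyl modules and the Poincar\'e polynomials of quiver varieties, arXiv:1103.4207.

\bibitem[KLTW]{KLTW} F. Kong, H. Li, S. Tan and Q. Wang, Twisted modules for toroidal vertex algebras, arXiv preprint, 2015.

\bibitem[Kos]{Kos} B. Kostant, Lie group representations on polynomial rings, {\em Amer. J. Math.} {\bf 85} (1963).

\bibitem[MN]{MN} K. McGerty and T. Nevins, Kirwan surjectivity for quiver varieties, {\em Invent. Math.} {\bf 212} (2018).

\bibitem[Na]{Na} H. Nakajima, Quiver varieties and Kac--Moody algebras, {\em Duke Math. J.} {\bf 91} (1998).

\bibitem[ST]{ST} A. Savage and P. Tingley, Quiver Grassmannians, quiver varieties and the preprojective algebra, {\em Pacific J. Math.} {\bf 251} (2011).

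\bibitem[SV]{SV} O. Schiffmann and E. Vasserot, On cohomological Hall algebras of quivers: generators, {\em J. Reine Angew. Math.} {\bf 760} (2020).

\bibitem[YZ]{YZ} Y. Yang and G. Zhao, The cohomological Hall algebra of a preprojective algebra, {\em Proc. London Math. Soc.} {\bf 116} (2018).

\end{thebibliography}

\end{document}
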